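\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{ques}[theo]{Question}
\newtheorem{conj}[theo]{Conjecture}
\newtheorem{clai}{Claim}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\DD}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fG}{\mathfrak G}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\begin{center}
{\large\bf Graded simple Lie algebras\\ with uniformly bounded homogeneous components}
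\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\noindent{\bf Abstract.} Mathieu classified the $\Z$-graded simple Lie algebras with components of bounded dimension, and Iohara and Mathieu classified the $\Z^n$-graded ones with all components of dimension one. We allow any rank and any bound. Let $L$ be a finitely generated $\Z^n$-graded simple complex Lie algebra with components of bounded dimension, whose support has positive density. We prove that $L$ is a multiloop algebra, a Cartan type Lie algebra of vector fields on a torus, or the special linear Lie algebra over a quantum torus. No root system, invariant form or Virasoro subalgebra is assumed, and the component of degree zero may vanish.

\medskip\noindent{\bf Key words:} graded simple Lie algebras; Block type Lie algebras; Cartan type Lie algebras; quantum tori; uniformly bounded modules.

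\noindent{\it Mathematics Subject Classification (2020):} 17B70; 17B65; 17B66; 17B50.}

\section{Introduction}

The study of graded simple Lie algebras of small growth goes back to Kac \cite{K}. For $\Z$-gradings the classification was obtained by Mathieu, first for components of bounded dimension \cite{M1} and then for polynomial growth \cite{M2}. In the presence of a Virasoro subalgebra, the bounded case has been extended to prime Lie algebras \cite{Mar} and to Lie superalgebras \cite{CLY}. Gradings by $\Gamma=\Z^n$ are much less understood, although examples have been known since the work of Block \cite{B}. Iohara and Mathieu \cite{IM} settled the case in which every component has dimension exactly one. Other results impose strong additional conditions, such as a finite root system \cite{BGK}, finiteness over the centroid \cite{ABFP}, ad-nilpotency of the homogeneous elements \cite{MZ}, or a Noetherian condition \cite{M4}.

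Three kinds of examples occur in this subject.
\begin{itemize}
\item[(I)] {\it Multiloop algebras} $\bigoplus_{\gamma\in\Gamma}\fs_{\bar\gamma}\otimes t^\gamma$, where $\fs$ is a finite dimensional simple Lie algebra graded by a quotient of $\Gamma$.
\item[(II)] Algebras of {\it Cartan type}. By this we mean graded subalgebras of ${\rm Der}\,\C[t_1^{\pm1},\dots,t_n^{\pm1}]$ that admit a homomorphism with dense image to one of Cartan's simple Lie algebras $W_r,S_r,H_r,K_r$ of formal vector fields in $r\le n$ variables. Generalized Witt algebras, Block algebras and the Virasoro-like algebra belong here.
\item[(III)] The algebras $\mathfrak{sl}_r(Q)=[M_r(Q),M_r(Q)]$. Here $Q$ is a {\it quantum torus}, that is, a twisted group algebra of a subgroup of $\Gamma$, and $\deg (E_{ij}t^\alpha)=\alpha+g_i-g_j$ for some $g_i\in\Gamma$. The case $r=1$ gives the sine algebras.
\end{itemize}

\begin{defi}
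Let $L=\bigoplus_{\gamma\in\Gamma}L_\gamma$ be a graded Lie algebra. Denote by $\DD$ the unital subalgebra of $\End L$ generated by $\ad L$, and by $\DD^+$ its ideal generated by $\ad L$.
\begin{itemize}
\item[(1)] We say that $L$
\begin{itemize}
\item[$\bullet$] is {\it graded simple} if $[L,L]\ne0$ and its only graded ideals are $0$ and $L$;
\item[$\bullet$] is {\it uniformly bounded} if there is $d$ with $\dim L_\gamma\le d$ for all $\gamma$;
\item[$\bullet$] has {\it bounded order} if there is $K$ such that $\DD$ is spanned by the products of at most $K$ elements of $\ad L$.
\end{itemize}
\item[(2)] A set $T\subset\Gamma$ has {\it positive density} if there are $\lambda>0$ and arbitrarily large cubes $F\subset\Gamma$, with any centres, such that $|T\cap F|\ge\lambda|F|$. The {\it support} of $L$ is $\Lambda=\{\gamma\mid L_\gamma\ne0\}$.
\end{itemize}
\end{defi}

For instance, $\Lambda$ has positive density if it contains all nonzero lattice points, or all lattice points of an open cone. The results of \cite{M1} and \cite{IM} answer two special cases of the following question.

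\begin{ques}\label{Q}
Is every uniformly bounded graded simple Lie algebra of type {\rm(I)}, {\rm(II)} or {\rm(III)}?
\end{ques}

Our first main result reduces the question, for finitely generated algebras, to those of bounded order.

\begin{theo}\label{T1}
A finitely generated uniformly bounded graded simple Lie algebra is a multiloop algebra, or is of Cartan type, or has bounded order.
\end{theo}

To treat bounded order we use the idea by which Su, Xia and Xu \cite[Theorem 1.3]{SXX} proved that a quasifinite irreducible module over the Block type algebra $\mathcal B(q)$ has a highest or lowest weight or is uniformly bounded. They apply finitely many homogeneous elements, all pointing in one direction, to a distant component. A common kernel would produce a highest or lowest weight vector. If there is none, the joint map is injective, and the distant component is controlled by a few fixed ones. Our second main result provides such elements in every direction of $\R^n$. Write $L_C=\bigoplus_{\gamma\in C}L_\gamma$.

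\begin{theo}\label{T2}
Let $L$ be a finitely generated uniformly bounded graded simple Lie algebra of bounded order, whose support has positive density. For every nonempty open convex cone $C\subset\R^n$,
$$\DD^+=\DD\,(\ad L_C)=(\ad L_C)\,\DD .$$
In particular, there are finitely many homogeneous elements of $L_C$ that act jointly injectively on every nontrivial irreducible graded $\DD$-module.
\end{theo}

In \cite{SXX} the injectivity bounds dimensions. Here it shows that all structure constants of $L$ are controlled by those in a fixed ball. This allows reduction modulo primes and leads to our final main result.

\begin{theo}\label{T3}
Let $L$ be a finitely generated uniformly bounded graded simple Lie algebra whose support has positive density. Then $L$ is isomorphic, as a graded Lie algebra, to
\begin{itemize}
\item[\rm(1)] a multiloop algebra, or
\item[\rm(2)] an algebra of Cartan type, or
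\item[\rm(3)] $\mathfrak{sl}_r(Q)$ for a quantum torus $Q$ and some $r\ge1$.
\end{itemize}
\end{theo}

In cases (1) and (3), each element of $L_0$ has finitely many eigenvalues. Hence only Cartan type occurs when the grading is a root space decomposition.

Several other ideas are borrowed. The passage from a polynomial identity to Pfaffians of Poisson brackets is familiar from the theory of Poisson identities \cite{F}. The argument with shrinking balls in Section 4 is modelled on Bieri--Strebel \cite{BS} and Boyle--Lind \cite{BL}. Reduction modulo $p$ was used by Mathieu \cite{M3} for Virasoro modules.

Theorem \ref{T3} falls short of Question \ref{Q} by its two hypotheses, finite generation and positive density, which we have not been able to remove. Also, unlike \cite{M1,IM}, we do not list the algebras of Cartan type up to isomorphism.

\begin{conj}
Theorem {\rm\ref{T3}} holds without the hypothesis on the support.
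\end{conj}

Throughout, $n\ge1$ and the ground field is $\C$ unless another is named. The Lie algebra $L$ is graded simple, it is generated by nonzero homogeneous elements $x_1,\dots,x_s$, and $\dim L_\gamma\le d$. Thus $L=\sum_i[x_i,L]$. We write $y$ for $\ad y\in\DD$, and $B_r$ for the Euclidean ball of radius $r$ about $0$. Since $\DD_0\subset\prod_\gamma\End L_\gamma$, the algebra $\DD_0$ satisfies the standard identity ${\rm St}_{2d}$. For the theorems of Amitsur--Levitzki and Kaplansky, and other facts on PI algebras, see \cite[Chapter 13]{MR}.

\section{Proof of Theorem \ref{T1}}

Let $I\subset S(L)$ be the associated graded ideal of $\ker(U(L)\to\DD)$ for the PBW filtration. It is $\Gamma$-graded and stable under $L$. We distinguish two cases, according to whether $L\subset\sqrt I$. The first lemma will also be used in positive characteristic.

\begin{lemm}\label{nil}
Let $\mathfrak g$ be a perfect Lie algebra generated by $z_1,\dots,z_l$, and let $J$ be a $\mathfrak g$-stable ideal of $S(\mathfrak g)$ containing all $z_i^N$. Put $q=2lN$. If the characteristic is $0$ or greater than $q$, then $S^q(\mathfrak g)\subset J$.
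\end{lemm}

\begin{proof}
Adjoin a variable $\tau$ with $\tau^{q+1}=0$. The maps $\exp(\tau^j\ad f)$, for $j\ge1$ and $f\in\mathfrak g$, generate a group of automorphisms of $(S(\mathfrak g)/J)[\tau]$. For $v\in\mathfrak g$ there are $g_i$ in this group with
$$\sum_i(g_iz_i-z_i)=\tau v .$$
Indeed, $g_i=1$ solves this modulo $\tau$. As $\mathfrak g=\sum[\mathfrak g,z_i]$, the lowest error term has the form $\tau^j\sum[f_i,z_i]$, and it is removed by replacing $g_i$ with $\exp(\tau^j\ad f_i)g_i$. The left side is a sum of $2l$ elements whose $N$-th powers vanish. Hence $v^q\in J$, and polarization gives the lemma.
\end{proof}

\begin{lemm}\label{pf}
If $L\not\subset\sqrt I$, then $L$ has a proper subalgebra of finite codimension.
\end{lemm}

\begin{proof}
The monoid generated by the $\deg x_i$ is a group. Otherwise some linear form $\ell$ is nonnegative on all $\deg x_i$ and positive on one of them. The ideal $L_{\{\ell>0\}}$ then equals $L$, which is impossible for a finitely generated perfect algebra. So for each nonzero homogeneous $z\in L$ there is a monomial $m_z$ in the $x_i$ such that $a_z=zm_z$ has degree $0$.

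Choose a minimal prime $P\supset I$ not containing $L$. It is graded and $L$-stable, so $P\cap L=0$. By the Nullstellensatz for countably generated $\C$-algebras, $P$ has a zero $\xi:L\to\C$ with all $\xi(x_i)\ne0$. Now
$$2^d\,{\rm St}_{2d}(a_1,\dots,a_{2d})=\sum_\sigma{\rm sgn}(\sigma)[a_{\sigma(1)},a_{\sigma(2)}]\cdots[a_{\sigma(2d-1)},a_{\sigma(2d)}].$$
Taking symbols, we see that $I$ contains the Pfaffian of the matrix of Poisson brackets of any $2d$ of the $a_z$. Hence the form $\xi([\cdot,\cdot])$ has rank less than $2d$ on the span of the differentials of the $a_z$ at $\xi$. The differential of $a_z$ lies in $\xi(m_z)z+\sum\C x_i$, so this span has codimension at most $s$ in $L$. Thus the form has finite rank. Its radical is a subalgebra, and it is proper because $L$ is perfect.
\end{proof}

The next lemma is standard (cf.\ \cite{ABFP}).

\begin{lemm}\label{cen}
Let $\fG$ be a $\Gamma$-graded simple Lie algebra over any field, and let $A$ be the unital algebra generated by $\ad\fG$. Let $Z$ be the span of the homogeneous $A$-endomorphisms of $\fG$. It is a commutative graded field, supported on a subgroup $\Gamma_0$.
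\begin{itemize}
\item[\rm(1)] Each nonzero $\fG_\beta$ is a simple $A_0$-module with endomorphism field $Z_0$.
\item[\rm(2)] Suppose these modules are finite dimensional and fall into finitely many isomorphism classes. Then for any homomorphism from $Z$ to a field $k$, the algebra $\fs=k\otimes_Z\fG$ is finite dimensional and simple. It is graded by $\Gamma/\Gamma_0$, with $\fs_{\bar\gamma}=k\otimes_{Z_0}\fG_\gamma$.
\end{itemize}
\end{lemm}

\begin{proof}
Graded simplicity makes each nonzero $\fG_\beta$ simple, and $\fG$ is the unique irreducible graded quotient of $A\otimes_{A_0}\fG_\beta$. Hence every isomorphism $\fG_\beta\to\fG_{\beta'}$ extends uniquely to an element of $Z$. This proves (1), and shows in (2) that $\fG$ is free of finite rank over $Z$. The graded density theorem gives $A=\End_Z\fG$, so $\ad\fs$ generates $\End_k\fs$.
\end{proof}

We recall the Cartan--Guillemin theory (see \cite{G} and \cite[Section 6]{BDK}). Let a linearly compact Lie algebra have an open subalgebra containing no nonzero ideal. Then it has a finite series of closed ideals whose factors are abelian or of the form $\fs\widehat\otimes\C[[z_1,\dots,z_m]]$. Here $\fs$ is finite dimensional simple or is one of $W_r,S_r,H_r,K_r$. In the latter case, the continuous derivations of the factor are formal vector fields in $r+m$ variables.

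\begin{lemm}\label{car}
If $L$ has a proper subalgebra $H$ of finite codimension, then $L$ is a multiloop algebra or is of Cartan type.
\end{lemm}

\begin{proof}
Let $\ft={\rm Hom}(\Gamma,\C)$ act by degree derivations, and put $\widetilde L=\ft\ltimes L$. Define $H^0=H$ and $H^{i+1}=\{y\in H^i\mid[\widetilde L,y]\subset H^i\}$. These subspaces have finite codimension, and their intersection is a proper graded ideal of $L$, hence zero. Apply the theory above to the completion of $\widetilde L$, and intersect the series with the closure of $L$. The top nonzero factor is nonabelian because $L$ is perfect. So $\widetilde L$ acts by continuous derivations on some $\fs\widehat\otimes\C[[z_1,\dots,z_m]]$, and $L$ maps to it with dense image. The kernel in $L$ is $\ft$-stable, hence zero.

If $\dim\fs<\infty$, we get a surjection $\pi:L\to\fs$, and $y\mapsto\pi(y)\otimes t^{\deg y}$ embeds $L$ in $\fs\otimes\C[\Gamma]$. Then $\dim\DD_0<\infty$, and $L$ is a multiloop algebra by Lemma \ref{cen}.

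Let $\fs$ be a Cartan algebra in $r$ variables. In its standard grading, $[\fs_1,\fs_i]=\fs_{i+1}$ for $i\ge2$, and $\dim\fs_i$ grows like $i^{r-1}$. So commutators of length less than $i$ in $\fs_1$, $\fs_2$ and the $\fs_1\otimes z_k$ span $\fs_i\otimes f$ for every monomial $f$ of degree at most $i-2$. By density, bases of these generating spaces are leading terms of elements of $L$. Thus $L$ has growth of degree at least $r+m$. Uniform boundedness gives $r+m\le n$.

Let $\mathcal K$ be the fraction field of the power series ring in the $r+m$ variables. Call $f\in\mathcal K$ homogeneous if it is a $\ft$-eigenvector with weight in $\Gamma$. The coordinates of homogeneous elements of $L$, in a $\mathcal K$-basis of $\mathcal KL$ chosen among them, are homogeneous. They are not all killed by $L$. Otherwise $L$ would span a finite dimensional Lie algebra over the field $\mathcal K^L$ and $\DD$ would be PI, whereas $\DD$ acts irreducibly on the infinite dimensional continuous dual of $\fs$.

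The graded ideal of $L$ killing all homogeneous functions is therefore zero. For a nonzero $y\in L_\gamma$, take a homogeneous $f$ with $y(f)\ne0$. Then $y(f)/f$ has weight $\gamma$. We may assume that $\Lambda$ generates $\Gamma$, since a torus with a smaller character lattice has its vector fields embedded in ${\rm Der}\,\C[\Gamma]$. Then all weights in $\Gamma$ occur, so a basis of $\ft$ is linearly independent over $\mathcal K$. Hence $r+m=n$, this basis is a $\mathcal K$-basis of the vector fields, and functions of weight $0$ are constant. The homogeneous functions thus span a copy of $\C[\Gamma]$, and $L\subset\C[\Gamma]\otimes\ft$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If $L\subset\sqrt I$, then $S^q(L)\subset I$ for some $q$ by Lemma \ref{nil}, so $L$ has bounded order. Otherwise apply Lemmas \ref{pf} and \ref{car}.
\end{proof}

\section{Uniformly bounded modules}

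From now on $L$ has bounded order, with constant $K$, and $\Lambda$ has positive density. Call a nontrivial irreducible graded $L$-module $V$ {\it admissible} if its components have dimension at most $d$ and the image of $U(L)$ in $\End V$ is spanned by products of at most $K$ elements of $L$. By the identity ${\rm St}_{2d}$, simple $\DD_0$-modules have dimension at most $d$. So every nontrivial irreducible graded left or right $\DD$-module is admissible, the latter via the antipode. This includes the graded dual $L^*$.

We shall use two observations. Let $y\in L$ be nonzero and homogeneous. Each $x_i$ is a combination of at most $d$ commutators $[y_1,[\dots,[y_k,y]]]$ with $k\le K$. Hence, in $U(L)$,
\begin{equation}\label{ayb}
x_i\ \mbox{ is a sum of at most $2^Kd$ terms $ayb$ with $a,b$ homogeneous.}
\end{equation}
Put $\kappa=(2^Kds)^{-1}$. Secondly,
\begin{equation}\label{move}
y\,y_1\cdots y_k=\sum_{E\subset\{1,\dots,k\}}y_{E^c}\,[y,y_E],
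\end{equation}
where $y_{E^c}$ is the ordered product of the $y_i$ with $i\notin E$, and $[y,y_E]$ is the iterated bracket of $y$ with the others.

\begin{lemm}\label{thick}
If $v$ is a nonzero homogeneous vector of an admissible module $V$, then $T_v=\{\gamma\mid L_\gamma v\ne0\}$ has positive density.
\end{lemm}

\begin{proof}
As $V$ has polynomial growth, there are radii $r_j$ with $\dim V_{B_{r_j+j}}/\dim V_{B_{r_j-j}}\to1$. For a graded subspace $N$, let $\nu(N)$ be the limit of $\dim N_{B_{r_j}}/\dim V_{B_{r_j}}$ along a fixed nonprincipal ultrafilter. Homogeneous operators do not increase $\nu$. Since $V=\sum x_iV$, \eqref{ayb} gives $\nu(yV)\ge\kappa$ for every nonzero homogeneous $y\in L$.

Choose a basis of $V$ consisting of homogeneous vectors $w=y_1\cdots y_kv$ with $k\le K$. For each $\gamma\in\Lambda$, the limiting proportion of basis vectors with $\gamma\in T_w$ is at least $\kappa$. So for every cube $F$, some $w$ satisfies $|T_w\cap F|\ge\kappa|\Lambda\cap F|$. By \eqref{move}, $T_w$ is covered by $2^K$ translates of $T_v$.
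\end{proof}

Let $C$ be a nonempty open convex cone, and fix $\gamma_0\in C\cap\Gamma$. For $c\ge0$ put $H_c=L_{c\gamma_0+C}$. These are decreasing ideals of $H_0=L_C$. Call $C$ {\it good} if there are $\lambda>0$ and cubes $F_i\subset i\gamma_0+C$, with sides tending to infinity, such that $|\Lambda\cap F_i|\ge\lambda|F_i|$.

Open half-spaces are good. Indeed, take $0\ne\xi\in(L_\alpha)^*$. The set $T_\xi\subset\Lambda$ has positive density by Lemma \ref{thick}, and it is invariant under $\gamma\mapsto\alpha-\gamma$. From a large cube in which it is dense, remove a strip about the boundary hyperplane and cut the rest into smaller cubes. One of these, reflected if necessary, is as required.

Fix a good cone $C$. Let $\mu$ be an extreme point of the compact convex set of translation invariant means on $\Gamma$. It is an ergodic measure on the Stone--\v Cech compactification, so the mean ergodic theorem gives
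\begin{equation}\label{erg}
\lim_{i\to\infty}\frac1{|F_i|}\sum_{\gamma\in F_i}\mu\big(A'\cap(A-\gamma)\big)=\mu(A')\mu(A)\qquad\mbox{for }A,A'\subset\Gamma .
\end{equation}
For a uniformly bounded graded space $N$, let $\mu(N)$ be the mean of $\dim N_\beta$, and call $N$ {\it null} if $\mu(N)=0$. A graded subspace $N$ of a module is {\it stable} if there is $c$ such that $\mu(N+eN)=\mu(N)$ for all homogeneous $e\in H_c$. Put $A_\gamma(N)=\{\beta\mid L_\gamma N_\beta\ne0\}$.

\begin{lemm}\label{key}
Let $V$ be admissible, and put $\delta=\lambda\kappa/(2^{K+1}d^2)$.
\begin{itemize}
\item[\rm(1)] A stable subspace $N\subset V$ is null or has $\mu(N)\ge\delta$.
\item[\rm(2)] Let $\mathcal N$ be a downward directed family of graded subspaces with $\inf_{N\in\mathcal N}\mu(N)>0$. There is $\tau>0$ such that $\liminf_i|F_i|^{-1}\sum_{\gamma\in F_i}\mu(A_\gamma(N))\ge\tau$ for all $N\in\mathcal N$.
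\end{itemize}
The same holds in any finite direct sum of shifts of $V$.
\end{lemm}

\begin{proof}
The last assertion follows by projecting to the summands. In (1) assume $\mu(N)>0$ and put $\mathcal N=\{N\}$.

Let $N^j$ be the sum of the spaces $aN$ over the words $a$ in the $x_i$ of length between $1$ and $j$. Put $m_j=\inf_{\mathcal N}\mu(N^j)$ and $m=\lim m_j$. Then $m>0$, since $N$ embeds in $\bigoplus x_iN$. Let $e\in L$ be nonzero and homogeneous. By perfectness and \eqref{ayb}, $N^j$ lies in a sum of $\kappa^{-1}$ spaces $aeN^{j'}$, with $j'$ independent of $N$. Hence $\lim_{j'}\inf_{\mathcal N}\mu(eN^{j'})\ge\kappa m$. Fix $j$ with $m_j\ge(1-\kappa/2)m$. For $j'\ge j$ we have $\mu(eN^{j'})-\mu(eN^j)\le\mu(N^{j'})-\mu(N^j)$. Taking limits along $\mathcal N$ and then in $j'$, we obtain
\begin{equation}\label{low}
\mu(eN^j)\ge\kappa m/2\qquad\mbox{for all such $e$ and all }N\in\mathcal N .
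\end{equation}

There is a finite set $P\subset\Gamma$, independent of $N$, such that $N^j$ lies in the span of the homogeneous vectors $y_1\cdots y_kw$ with $k\le K$, $w\in N$, and all subsums of the $\deg y_i$ in $P$. If $e\in L_\gamma$ does not kill $(N^j)_\beta$, then \eqref{move} gives $\beta\in P+A_{\gamma+p}(N)$ for some $p\in P$. Thus \eqref{low} implies
$$\kappa m/2\le d\,|P|\sum_{p\in P}\mu(A_{\gamma+p}(N))\qquad\mbox{for }\gamma\in\Lambda.$$
Averaging over $F_i$ proves (2).

For (1), put $A=\supp N$. Each nonzero $(N^j)_\beta$ lies in the span of at most $d$ of the above vectors. Let $P_\beta\subset P$ be the set of degrees of the corresponding products $y_{E^c}$, so that $|P_\beta|\le2^Kd$. Put $A'_p=\{\beta\in\supp N^j\mid p\in P_\beta\}$. Then $\sum_p\mu(A'_p)\le2^Kdm$.

Let $\gamma\in F_i$ with $i$ large. The brackets $[e,y_E]$, for $e\in L_\gamma$, lie in a finite dimensional subspace of $H_c$, which preserves $N$ outside a null set of degrees. So, outside a null set of $\beta$, the condition $e(N^j)_\beta\ne0$ forces $\beta+\gamma\in A+P_\beta$. By \eqref{low},
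$$\kappa m/2\le d\sum_{p\in P}\mu\big(A'_p\cap(A+p-\gamma)\big)\qquad\mbox{for }\gamma\in\Lambda\cap F_i .$$
Averaging and using \eqref{erg}, we get $\lambda\kappa m/2\le2^Kd^2m\,\mu(A)$. Hence $\mu(N)\ge\mu(A)\ge\delta$.
\end{proof}

\begin{prop}\label{nohw}
If $C$ is good, no nonzero homogeneous vector of an admissible module $V$ is killed by any $H_c$.
\end{prop}

\begin{proof}
Suppose the contrary. The vectors killed by some $H_c$ form a graded submodule, so they exhaust $V$. By Lemma \ref{thick} and the Krein--Milman theorem, we can choose $\mu$ so that $\mu(Lv)>0$ for one homogeneous $v$. The homogeneous vectors with $\mu(Lv)=0$ span a submodule, so $\mu(Lv)>0$ for all nonzero homogeneous $v$.

For homogeneous $v$, define $\phi_v:L\to V$ by $\phi_v(y)=yv$. Then $[e,\phi_v]=\phi_{ev}$ for $e\in L$. For a finite set $\Phi$ of homogeneous vectors, let $\phi_\Phi:L\to\bigoplus_{v\in\Phi}V$ be the joint map, with the summands shifted so that it has degree $0$. For a graded subspace $V'\subset V$ put
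$$\rho(V')=\sup_{\Phi\subset V'}\mu(\phi_\Phi L)\le d .$$
We shall prove the following.
\begin{itemize}
\item[$(*)$] If $V'\ne0$ is invariant under some $H_c$, there are $c'$ and a graded subspace $V''$ with $H_{c'}V'\subset V''\subset V'$ and $\rho(V'')\le\rho(V')-\delta$.
\end{itemize}
This suffices. Indeed, repeated use of $(*)$ shows that some $H_c$ acts nilpotently on $V$. Take a non-null space $e_1\cdots e_jV$, with homogeneous $e_i\in H_c$ and $j\ge0$ maximal. All its graded subspaces are stable. Its part on a suitable coset of $k\Gamma$, for large $k$, contradicts Lemma \ref{key}(1).

To prove $(*)$ we work in the category of uniformly bounded graded spaces modulo null spaces. A {\it morphism} between stable spaces will mean a homogeneous map which commutes, in this category, with some $H_c$. Kernels and images of morphisms are stable.

By Lemma \ref{key}(1), adding a vector to $\Phi$ either leaves $\mu(\ker\phi_\Phi)$ unchanged or lowers it by at least $\delta$. So there is $\Phi\subset V'$ such that every $\phi_v$ with $v\in V'$ factors through $M=\phi_\Phi L$, by a morphism $\psi_v:M\to V$. We have $\mu(M)=\rho(V')>0$.

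Put $\epsilon=\delta/(3d)$. Choose a non-null stable $N\subset M$ such that $\mu(N)$ exceeds the infimum over all such subspaces by less than $\epsilon$. Call the non-null stable subspaces $N'\subset N$ {\it domains}. They satisfy $\mu(N/N')<\epsilon$, so any two of them intersect in a domain. By Lemma \ref{key}(1), a morphism from a domain to $V$ or to $N$ is zero or injective.

Identify morphisms that agree on a smaller domain. The resulting germs with values in $N$ span a graded division algebra $\Delta$, and those with values in $V$ span a graded right $\Delta$-module $\HH$. Fix $c_0$ such that $H_{c_0}$ kills $\Phi$ and preserves $N$ and $V'$. For homogeneous $e\in H_{c_0}$ and a morphism $\theta$ on $N'$, the map $[e,\theta]$ is a morphism on the domain $N'\cap e^{-1}N'$. So $e$ acts on $\Delta$ and $\HH$, satisfying the Leibniz rule, and $[e,\psi_v]=\psi_{ev}$.

\begin{clai}
The $\Delta$-module $\HH$ is finitely generated.
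\end{clai}

Let $\psi_1,\dots,\psi_k$ be morphisms from a domain $N'$ to $V$, with $k\delta>d$. The sum map $\bigoplus N'\to V$ has a non-null kernel. Pass to a minimal set of summands for which this holds. The kernel then projects injectively to each remaining summand. It therefore defines nonzero germs $\theta_i\in\Delta$ with $\sum\psi_i\theta_i=0$. This proves Claim 1.

For a domain $N'$, let $\widehat N'$ be the sum of those $N_\beta$ that are contained in $N'$. These spaces form a downward directed family, and $\mu(\widehat N')\ge\delta-d\epsilon>0$. Finitely many germs of degree $0$ act as matrices of size at most $d$ on the components of a suitable $\widehat N'$. A germ that vanishes on $\widehat N'$ is zero.

\begin{clai}
The division algebra $\Delta_0$ is finite dimensional over the field $Z_0$ of central elements of $\Delta$ of degree $0$.
\end{clai}

By the last paragraph, $\Delta_0$ satisfies ${\rm St}_{2d}$, so it is finite dimensional over its centre $Z$. The nonzero homogeneous elements of $\Delta$ act on $Z$ by conjugation, with fixed field $Z_0$. By the primitive element theorem, it is enough to bound the sizes of the orbits.

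Let $\theta\in Z$, and let $\theta_i=t_i^{-1}\theta t_i$, $1\le i\le k$, be distinct conjugates. Choose a domain $N'$ on which the $\theta_i$ commute, $\theta t_i=t_i\theta_i$, and all $t_i$ and all $\theta_i-\theta_j$ with $i\ne j$ are injective. A component $N_\beta$ of $\widehat N'$ is the sum of at most $d$ joint generalized eigenspaces $W$ of the $\theta_i$. On each $W$ the eigenvalues $\lambda_1,\dots,\lambda_k$ are distinct. Let $\gamma$ lie deep enough in $C$. Outside a null set of $\beta$, the subspace $t_iL_{\gamma-\deg t_i}W$ of $N_{\beta+\gamma}$ is killed by a power of $\theta-\lambda_i$. So for each $W$ at most $d$ of these subspaces are nonzero. Hence
$$\sum_{i=1}^k\mu\big(A_{\gamma-\deg t_i}(\widehat N')\big)\le d^2 .$$
Averaging over $\gamma$ and applying Lemma \ref{key}(2), we get $k\tau\le d^2$, with $\tau$ independent of $N'$. This proves Claim 2.

\begin{clai}
$[e,\theta]=0$ for all homogeneous $e\in H_{c_0}$ and all $\theta\in Z_0$.
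\end{clai}

Suppose that $t=[e,\theta]\ne0$, and put $a=t^{-1}e$. This is a map of degree $0$, defined on a domain. Since $\theta$ commutes with $t$, we have $[a,\theta]=1$ on a domain $N'$. Taking the trace on a component of $\widehat N'$ gives a contradiction. This proves Claim 3.

The support of $\Delta$ is a subgroup of $\Gamma$, hence finitely generated. By Claims 1 and 2, $\Delta$ and $\HH$ are generated by $Z_0$ and finitely many germs. These germs commute with $H_{c'}$ for some $c'\ge c_0$. By Claim 3, $H_{c'}$ acts as zero on $\HH$. So $\psi_{ev}$ vanishes on $N$ for all homogeneous $e\in H_{c'}$ and $v\in V'$. Let $V''$ be spanned by the homogeneous $v\in V'$ for which $\psi_v$ vanishes on $N$. Then $H_{c'}V'\subset V''$ and $\rho(V'')\le\mu(M)-\mu(N)\le\rho(V')-\delta$. This proves $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
First let $C$ be good, and put $X=\DD/\DD L_C$. Every vector of $X$ is killed by some $H_c$. The submodule $LX$ is finitely generated and satisfies $L(LX)=LX$. If it were nonzero, it would have an admissible quotient, contrary to Proposition \ref{nohw}. Hence $\DD^+=\DD L_C$. The same argument for right modules gives $\DD^+=L_C\DD$. Expressing the $x_i$ in this way, we get
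\begin{equation}\label{surj}
L=\sum_j[y_j,L]\qquad\mbox{for finitely many homogeneous }y_j\in L_C .
\end{equation}

Apply this to half-spaces. By compactness of the sphere, there are $\epsilon>0$ and a finite set $Y$ of homogeneous elements with the following property: for every unit vector $u$, $L$ is the sum of the $[y,L]$ with $y\in Y$ and $\langle u,\deg y\rangle\ge\epsilon$. Let $p\in\R^n$, let $\gamma$ be a point of $\Lambda$ nearest to $p$, and take $u$ in the direction of $\gamma-p$. Then $\gamma-\deg y\in\Lambda$ for one of these $y$. This point would be nearer to $p$ if $|\gamma-p|$ exceeded a constant depending only on $Y$ and $\epsilon$. So $\Lambda$ meets every ball of some fixed radius, and every cone is good.
\end{proof}

\section{Reduction modulo primes}

We keep the assumptions of Section 3. A word in homogeneous elements of $L$, read from right to left, traces a polygonal path in $\Gamma$ whose steps are the degrees of its letters. Unless another starting point is given, the path starts at $0$. All equalities between words are meant in $\DD$.

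\begin{lemm}\label{straight}
For each $\eta>0$ there are a constant $c_\eta$ and a finite set $S\supset\{x_1,\dots,x_s\}$ of homogeneous elements with the following property. Every element of $L_\gamma$ is a combination of words in $S$ whose vertices lie within distance $\eta|\gamma|+c_\eta$ of the segment $[0,\gamma]$.
\end{lemm}

\begin{proof}
Let $\eta'>0$ be small. By \eqref{surj} for narrow cones and compactness, there is a finite set $S$ such that, for every unit vector $u$, $L$ is the sum of the $[y,L]$ with $y\in S$ and $\langle u,\deg y\rangle>(1-\eta')|\deg y|$. Take $u=\gamma/|\gamma|$. If $|\gamma|$ exceeds a suitable $R$, these $y$ satisfy
$$|\gamma-\deg y|\le|\gamma|-(1-2\eta')|\deg y|.$$
Add the $x_i$ and a homogeneous basis of $L_{B_R}$ to $S$. By induction, $L_\gamma$ is spanned by commutators in $S$ whose letters have total Euclidean length at most $|\gamma|/(1-2\eta')+R$. Each word in the expansion of such a commutator is a path of that length from $0$ to $\gamma$. For small $\eta'$ this gives the assertion.
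\end{proof}

\begin{lemm}\label{ball}
There are a finite homogeneous generating set $S$ of $L$, a finitely generated subring $\OO\subset\C$ and a ball $B$ such that every word in $S$ of degree $0$ is an $\OO$-linear combination of words of degree $0$ with all vertices in $B$.
\end{lemm}

\begin{proof}
Theorem \ref{T2} and perfectness give $\DD^+=\DD^+L_C$ for every open half-space $C$. By compactness, there are $\epsilon,b>0$ with the following property. For every unit vector $u$, each $x_i$ is a combination of words $aa'$ in $x_1,\dots,x_s$ of length at most $b$, with $a$ nonempty and $\langle u,\deg a'\rangle\le-\epsilon$. Put $\sigma=\max|\deg x_i|$ and $\eta=\epsilon/(4\sigma b)$, and take $S$ from Lemma \ref{straight}.

Let $t$ be a large integer. Below, $O(1)$ denotes quantities bounded independently of $t$ and $u$. Write $z\in S$ in terms of the $x_i$, and apply the above rule $t$ times, each time to the rightmost letter of the left factor. We obtain
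\begin{equation}\label{push}
z=\mbox{a combination of words }z'z''\mbox{ with }\langle u,\deg z''\rangle\le-\epsilon t,
\end{equation}
each with at most $bt+O(1)$ letters.

Consider a closed path in $S$ whose farthest vertex has norm $r$, where $r$ is very large compared with $t$. Rewrite by \eqref{push} each step that starts at a vertex $\beta$ with $|\beta|>r-\epsilon t$, using $u=\beta/|\beta|$. Cut each run of rewritten steps at the points between $z''$ and $z'$. This gives pieces with at most $2bt+O(1)$ letters. Their endpoints, and the endpoints of the unchanged steps, have norm at most $r-\epsilon t+O(1)$.

Take one piece, let $u$ be the direction of its starting point, and call $\langle u,\cdot\rangle$ the height. By PBW reordering, the piece is a combination of products of commutators of its letters in which the factors of negative height act first. No vertex of such a product is higher than both endpoints. Each factor has degree of norm at most $2\sigma bt+O(1)$. Expand the factors by Lemma \ref{straight}. All new vertices have height at most
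$$r-\epsilon t+2\eta\sigma bt+O(1)=r-\epsilon t/2+O(1).$$
They lie at distance $O(t)$ from the starting point, so for large $r$ their norms exceed their heights by at most $1$.

Fix $t$ so large that these norms are at most $r-1$. Then, for $r$ greater than some $r_0$, every closed path in $B_r$ is a combination of closed paths in $B_{r-1}$. For fixed $t$ the procedure uses only finitely many relations. Let $\OO$ be generated by their coefficients, and put $B=B_{r_0}$.
\end{proof}

Let $L_\OO$ and $\DD_\OO$ be the Lie and the unital associative $\OO$-algebras generated by $S$. Put $\alpha=\deg x_1$, and choose a homogeneous basis of $L_{\alpha+B}$ containing $x_1$. After adjoining finitely many elements to $\OO$, we may assume:
\begin{itemize}
\item[(a)] the matrix entries of the elements of $S$ between these basis vectors lie in $\OO$;
\item[(b)] $L_\OO=[L_\OO,L_\OO]=\DD_\OO x_1$;
\item[(c)] for $z\in S$, the operator $z^{K+1}$ is an $\OO$-combination of products of at most $K$ elements of $L_\OO$.
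\end{itemize}
By Lemma \ref{ball}, $(L_\OO)_\alpha$ lies in the $\OO$-span of the chosen basis. By simplicity, finitely many words in $S$ map any given $L_\gamma$ jointly injectively into $L_\alpha$. Therefore
\begin{equation}\label{form}
\mbox{each $(L_\OO)_\gamma$ is a finitely generated $\OO$-module, and }L=\C\otimes_\OO L_\OO .
\end{equation}

\begin{lemm}\label{red}
Let $\fm$ be a maximal ideal of $\OO$, of residue characteristic $p$, and let $k_\fm$ be an algebraic closure of $\OO/\fm$. There are a finite dimensional simple Lie $k_\fm$-algebra $\fs^\fm$, graded by a quotient $G_\fm$ of $\Gamma$, and a homomorphism $L_\OO\to\fs^\fm$, such that the image of $(L_\OO)_\gamma$ spans $\fs^\fm_{\bar\gamma}$ and $\dim\fs^\fm_{\bar\gamma}\le d$ for all $\gamma$. If $p$ is large enough, $\fs^\fm$ is classical.
\end{lemm}

\begin{proof}
By \eqref{form} and Nakayama's lemma, $L_\OO/\fm L_\OO\ne0$. It is perfect and finitely generated, so it has a graded simple quotient $\fG$.

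Consider the matrices indexed by $B\cap\Gamma$ whose $(\beta',\beta)$ entry lies in $\DD_{\beta'-\beta}$. Let $\mathcal E$ be the $\OO$-algebra of such matrices generated by the diagonal idempotents $e_\beta$ and the steps from $S$ inside $B$. It is finitely generated, and it is PI because it embeds in $\prod_\gamma\End L_{\gamma+B}$. Lemma \ref{ball} says that $(\DD_\OO)_0=e_0\mathcal Ee_0$.

Every simple $e_0\mathcal Ee_0$-module has the form $e_0W$ with $W$ a simple $\mathcal E$-module. Simple modules over an affine PI algebra over a field are finite dimensional. As $\OO/\fm$ is finite, each $\fG_\beta$ is finite. By Lemma \ref{cen}(1), the field $Z_0$ is finite, and the identity ${\rm St}_{2d}$ gives $\dim_{Z_0}\fG_\beta\le d$. The $(\DD_\OO)_0$-module $\fG_\beta$ is determined by the matrices of $S$ on $\fG_{\beta+B}$, for which there are only finitely many possibilities. So Lemma \ref{cen}(2) produces $\fs^\fm$.

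By (b), (c) and Lemma \ref{nil}, there is $q$, independent of $\fm$, such that for $p>q$ the algebra generated by $\ad\fs^\fm$ is spanned by products of fewer than $q$ elements. By the Block--Wilson--Strade--Premet theorem \cite{St}, a finite dimensional simple Lie algebra over an algebraically closed field of characteristic $p>7$ is classical (the exceptional types included) or of Cartan type. An algebra $\fs$ of Cartan type has a Lie filtration
$$\fs=\fs_{(-2)}\supset\fs_{(-1)}\supset\fs_{(0)}\supset\cdots\qquad\mbox{with }\fs_{(0)}\ne\fs,\ \ \fs_{(p-2)}\ne0 .$$
If $\fs^\fm$ had such a filtration and $p-2\ge2q$, the ideal generated by $\fs_{(p-2)}$ would lie in $\fs_{(0)}$. This contradicts simplicity.
\end{proof}

We need the following facts from \cite[Chapters 2 and 3]{EK}. The field is algebraically closed of characteristic $p>3$, $G$ is an abelian group, and $N>8$.
\begin{itemize}
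\item[(i)] A $G$-graded matrix algebra $M_N$ has the form $M_r(D)$, with $\deg E_{ij}=g_i-g_j$. Here $D$ is a twisted group algebra of a subgroup $T\subset G$ of order prime to $p$.
\item[(ii)] A $G$-grading of $\mathfrak{psl}_N$ is either induced by a $G$-grading of $M_N$, or becomes so after $G$ is factored by a subgroup of order $2$. In the second case $T$ is an elementary $2$-group.
\item[(iii)] A $G$-grading of $\mathfrak{so}_N$ or $\mathfrak{sp}_N$ is induced by a grading of $M_N$ preserved by the involution, and $T$ is an elementary $2$-group. The form defining the involution can be taken block diagonal over $D$, with blocks of size one and hyperbolic blocks of size two. For two blocks $i,j$ of size one, $2(g_i-g_j)\in T$.
\end{itemize}

\begin{lemm}\label{typeA}
If $p$ and $\dim\fs^\fm$ are large enough, then $\fs^\fm=\mathfrak{sl}_N$ with $p\nmid N$, and its grading is induced by a grading $M_N=M_r(D)$ with $r\le d+2$.
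\end{lemm}

\begin{proof}
The group $G_\fm$ has $n$ generators, so an elementary $2$-group $T$ as above has order at most $2^n$. In the second case of (ii), the diagonal matrices show that $r\le2d+2$. In case (iii), each hyperbolic block gives an element of $\fs^\fm$ of degree $0$, and each pair of blocks of size one gives a homogeneous element whose degree is killed by $4$. These elements are linearly independent and lie in at most $4^n$ components, so again $r$ is bounded. In both cases $N$ is bounded. There remains the first case of (ii). There the diagonal matrices give $r\le d+2$, so $N=r\sqrt{|T|}$ is prime to $p$ for large $p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
By Theorem \ref{T1} we may assume that $L$ has bounded order. Choose an ultrafilter on the countable set of maximal ideals of $\OO$ that contains all nonempty Zariski open sets. Write $\prod'$ for the ultraproduct. The field $\prod'k_\fm$ is algebraically closed, has the cardinality of the continuum, and contains $\OO$. So we may identify it with $\C$ over $\OO$. By \eqref{form} and Lemma \ref{red}, we obtain a surjective graded homomorphism
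\begin{equation}\label{iso}
L\longrightarrow\bigoplus_{\gamma\in\Gamma}{\prod}'\,\fs^\fm_{\bar\gamma}.
\end{equation}
By (b) it does not kill $x_1$, so it is an isomorphism.

\medskip\noindent{\it Case 1: $\dim\fs^\fm$ is bounded on a set in the ultrafilter.} Then $\fs=\prod'\fs^\fm$ is a finite dimensional simple Lie algebra. It is generated by the image of $S$, since commutators of bounded length span each $\fs^\fm$. Let $\Gamma_0$ consist of the elements of $\Gamma$ that vanish in almost all $G_\fm$. Then $\fs$ is graded by $\Gamma/\Gamma_0$, and \eqref{iso} identifies $L$ with its multiloop algebra.

\medskip\noindent{\it Case 2: $\dim\fs^\fm$ tends to infinity along the ultrafilter.} Lemma \ref{typeA} applies to almost all $\fm$, and we may take $r$ constant. Put
$$R=\bigoplus_{\gamma\in\Gamma}{\prod}'(M_N)_{\bar\gamma},\qquad Q=\bigoplus_{\gamma\in\Gamma}{\prod}'D_{\bar\gamma}.$$
The algebra $Q$ is a graded division algebra with components of dimension at most one, hence a quantum torus. By \eqref{iso}, $L$ is the span of the homogeneous elements of $R$ of trace zero. Thus $L\supset[R,R]\supset[L,L]=L$.

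The idempotents $E_{ii}\in R$ have sum $1$, and $E_{ii}RE_{ii}\cong Q$. Every nonzero homogeneous element of $E_{ii}RE_{jj}$ has an inverse in $E_{jj}RE_{ii}$. So $R$ is a direct product of graded matrix algebras over $Q$. If there were two factors, a nonzero combination of their identities would have trace zero and would be central in $L$. Hence $R=M_r(Q)$, and $L\cong\mathfrak{sl}_r(Q)$.
\end{proof}

\end{document}
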